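\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Contraction semigroups on noncommutative $L^p$-spaces]
{$R$-sectoriality and $H^\infty$ functional calculus for contraction
semigroups on noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $(T_t)_{t\geq0}$ be a contraction semigroup on a noncommutative $L^p$-space,
$1<p<\infty$, with generator $-A$. We prove that $A$ is always $R$-sectorial, and
that it has maximal regularity whenever the semigroup is contractive on a sector.
If the semigroup is contractive on $L^2$ and on one other space $L^q$, we prove
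that $A$ has a bounded $H^\infty$ functional calculus on $L^p$ for every $p$
strictly between $2$ and $q$. No positivity, complete boundedness, symmetry or
dilation is assumed. We also answer a question of Le Merdy by constructing a
bounded analytic semigroup on $L^p(0,1)$ whose square functions are pairwise
inequivalent.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, let
$1<p<\infty$, and let $-A$ generate a bounded analytic semigroup $(T_t)_{t\geq0}$ on
$L^p(M)$. When $M$ is commutative, the square function of order $\alpha>0$ is
$$
\norm{x}_{A,\alpha}=\Bignorm{\Bigl(\int_0^\infty
\vert (tA)^\alpha T_tx\vert^2\,\frac{dt}{t}\Bigr)^{\frac12}}_p .
$$
For general $M$ we use the same notation for its analogue from \cite{JLX}. Le Merdy
\cite{LM2} showed that on a commutative $L^p$-space, square function estimates for $A$
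and $A^*$ force $A$ to be $R$-sectorial and to have a bounded $H^\infty$ calculus, both
with an angle $<\frac\pi2$. He asked what happens on noncommutative $L^p$-spaces, and
whether the $\norm{\ }_{A,\alpha}$ are always equivalent. His conclusion on the calculus
was recently recovered in \cite{SMR} without Pisier's property $(\alpha)$, which was the
obstacle in the noncommutative case. There remains the more basic problem of knowing
which semigroups on $L^p(M)$ have these properties. Our purpose is to derive them from
contractivity alone.

\bigskip
Let us fix the terminology; see \cite{CDMY,H,HNVW} for full accounts. Semigroups are
strongly continuous, and $\Sigma_\omega=\{z\neq0:\vert\arg z\vert<\omega\}$. A set of
operators on a Banach space $X$ is $R$-bounded, with $R$-bound at most $C$, if
$$
\E\Bignorm{\sum_k\varepsilon_kS_kx_k}^2\leq C^2\,\E\Bignorm{\sum_k\varepsilon_kx_k}^2
$$
for all finite families of $S_k$ in the set and $x_k\in X$, the $\varepsilon_k$ being
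independent random signs. A closed densely defined operator $A$ is sectorial of type
$\omega$ (resp. $R$-sectorial of $R$-type $\omega$) if
$\sigma(A)\subset\overline{\Sigma_\omega}$ and
$\{z(z-A)^{-1}:z\notin\overline{\Sigma_\theta}\}$ is bounded (resp. $R$-bounded) for each
$\theta\in(\omega,\pi)$. Let $H_0^\infty(\Sigma_\theta)$ consist of the bounded analytic
functions on $\Sigma_\theta$ with power decay at $0$ and at $\infty$. For such $f$ a Cauchy
integral defines $f(A)$, and $A$ has a bounded $H^\infty(\Sigma_\theta)$ functional calculus
if $\norm{f(A)}\leq C\sup_{\Sigma_\theta}\vert f\vert$ for all of them.

On commutative $L^p$-spaces, the classical sufficient conditions involve the order.
Generators of positive contraction semigroups have a bounded calculus, by Fendler's
dilation \cite{Fe} and transference, and they have maximal regularity in the analytic
case by a theorem of Weis \cite{W2} which extends that of Lamberton \cite{La}. Carbonaro
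and Dragi\v cevi\'c \cite{CD} found the optimal angle for symmetric semigroups which are
contractive on all $L^p$-spaces. The question of dispensing with positivity is Problem~3
in \cite{Fa}. On $L^p(M)$, the usual dilation theorem fails even for completely positive
contractions \cite{JL}. There, $R$-sectoriality was obtained in \cite[Chap.~5]{JLX} and
\cite{LMX} under positivity assumptions, for semigroups which are contractive on both
$L^1(M)$ and $M$. A bounded calculus was obtained in \cite{JLX} for special classes of
semigroups, mainly through dilations.

Our first result needs nothing but the inequality $\norm{T_t}\leq1$ on a single space.

\begin{theorem}\label{Main1}
Let $1<p<\infty$ and let $-A$ generate a contraction semigroup on $L^p(M)$.
\begin{itemize}
\item[(1)] For $0<\omega<\frac\pi2$, the set $\{z(z+A)^{-1}:z\in\Sigma_\omega\}$ has
$R$-bound at most $C_p/\cos\omega$, where $C_p$ depends only on $p$. In particular $A$ is
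$R$-sectorial of $R$-type $\frac\pi2$.
\item[(2)] If the semigroup has a contractive analytic extension to $\Sigma_\delta$, with
$0<\delta<\frac\pi2$, then $A$ is $R$-sectorial of $R$-type $\frac\pi2-\delta$. Hence $A$ has
maximal regularity, and its square functions $\norm{\ }_{A,\alpha}$ are all equivalent.
\end{itemize}
\end{theorem}

Contractivity on $L^2(M)$ and on one more space, however close to it, gives the
functional calculus.

\begin{theorem}\label{Main2}
Let $1\leq q\leq\infty$, $q\neq2$. Let $(T_t)_{t\geq0}$ be a contraction semigroup on
$L^2(M)$ such that $\norm{T_tx}_q\leq\norm{x}_q$ for $x\in L^2(M)\cap L^q(M)$ and $t\geq0$. Let
$p$ lie strictly between $2$ and $q$, and let $-A$ be the generator on $L^p(M)$.
\begin{itemize}
\item[(1)] $A$ has a bounded $H^\infty(\Sigma_\theta)$ functional calculus for each
$\theta\in(\frac\pi2,\pi)$, with a bound depending only on $p,q,\theta$.
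\item[(2)] If the semigroup has a contractive analytic extension to $\Sigma_\delta$ on
$L^p(M)$, then the calculus is bounded for each $\theta>\frac\pi2-\delta$. Hence
$\norm{x}_{A,\alpha}\approx\norm{x}_p$ on the closure of the range of $A$, for each $\alpha>0$.
\end{itemize}
\end{theorem}

If contractivity is dropped, the last assertion of Theorem \ref{Main1} can fail. This
settles the question of \cite[Section 4.1]{LM2}.

\begin{theorem}\label{Main3}
Let $1<p<\infty$, $p\neq2$. There is an operator $A$ on $L^p(0,1)$, sectorial of every
positive type, for which no two of the square functions $\norm{\ }_{A,\alpha}$, $\alpha>0$,
are equivalent.
\end{theorem}

As usual, $\lesssim$ stands for an inequality up to a multiplicative constant, and $\approx$
for a two-sided one. Section 2 contains estimates on the norm of $L^p(M)$. The three
theorems are proved in Sections 3, 4 and 5. Section 6 gives examples and describes what is
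left open.

\section{Preparatory results}

We write $L^p$ for $L^p(M)$ and refer to \cite{PX} for the standard properties of these
spaces. We fix $2<p<\infty$ and set
$$
s=\frac p2-1,\qquad \Phi(x)=\norm{x}_p^p,\qquad J(t)=t\vert t\vert^{p-2}\quad(t\in\mathbb R).
$$
The implicit constants in this section depend only on $p$, and they stay bounded when $p$
ranges over a compact subset of $(2,\infty)$. This will matter in Section 4.

Equip $M_2(M)$ with the trace $\frac12{\rm tr}\otimes\tau$, still denoted by $\tau$. Then
$x\mapsto\hat x=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$
is a real linear map with selfadjoint values, and it preserves all $L^r$-norms. The convex
function $\Phi$ has the real linear derivative $\Phi'(x)h=p\,\tau(J(\hat x)\hat h)$. We set
$$
B(x,h)=\Phi(x+h)-\Phi(x)-\Phi'(x)h,\qquad
W(x,h)=\tau\bigl(\vert\hat x\vert^{p-2}\hat h^2\bigr)=\norm{\vert\hat x\vert^s\hat h}_2^2 .
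$$
Since $\hat h^2={\rm diag}(hh^*,h^*h)$, we have $W(x,ch)=\vert c\vert^2W(x,h)$ for
$c\in\mathbb C$. Forms of this kind are used in \cite{Ar} to study contractive projections.

\begin{lemma}\label{Deriv}
Let $x,y,h\in L^p$ and put $V=W(x,\cdot)+W(y,\cdot)$. Then
\begin{gather*}
(\Phi'(x)-\Phi'(y))(x-y)\approx V(x-y),\\
\vert(\Phi'(x)-\Phi'(y))h\vert\lesssim V(x-y)^{\frac12}V(h)^{\frac12}.
\end{gather*}
\end{lemma}

\begin{proof}
By density we may assume that $x,y,h\in L^2\cap M$ and that $\hat x=\sum\lambda_ie_i$ and
$\hat y=\sum\mu_je'_j$, where $(e_i)$ and $(e'_j)$ are finite partitions of $1$ into
projections. Put
$$
m_{ij}=\int_0^1J'(t\lambda_i+(1-t)\mu_j)\,dt\approx\vert\lambda_i\vert^{p-2}+\vert\mu_j\vert^{p-2}.
$$
Then $J(\hat x)-J(\hat y)=\sum m_{ij}\,e_i(\hat x-\hat y)e'_j$ and
$\sum m_{ij}\norm{e_i\hat he'_j}_2^2\approx V(h)$. This gives the first assertion, and the
second one follows by Cauchy-Schwarz.
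\end{proof}

\begin{lemma}\label{Taylor}
We have $B(x,h)\approx W(x,h)+\Phi(h)$ for $x,h\in L^p$.
\end{lemma}

\begin{proof}
Writing $B(x,h)=\int_0^1(\Phi'(x+th)-\Phi'(x))h\,dt$, we get $B(x,h)\gtrsim W(x,h)$ from
Lemma \ref{Deriv}. Clarkson's inequality and convexity give
$$
\Phi(x+h)+\Phi(x)\geq2\Phi(x+\tfrac h2)+2\Phi(\tfrac h2)\geq2\Phi(x)+\Phi'(x)h+2^{1-p}\Phi(h),
$$
so $B(x,h)\gtrsim\Phi(h)$. In the other direction,
$B(x,h)\leq(\Phi'(x+h)-\Phi'(x))h$. By Lemma \ref{Deriv} it therefore suffices to prove
that $W(x+h,h)\lesssim W(x,h)+\Phi(h)$.

Dropping the hats, we assume that $x,h$ are selfadjoint, bounded and in $L^2$, with
$\norm{h}_p=1$. Put $w=x+h$, $a=\norm{\vert w\vert^sh}_2$ and $b=\norm{\vert x\vert^sh}_2$. For
$0\leq\sigma\leq s$, the three lines theorem yields
$$
\norm{\vert w\vert^\sigma h}_{p/(\sigma+1)}\leq a^{\sigma/s},\qquad
\norm{\vert x\vert^\sigma h}_{p/(\sigma+1)}\leq b^{\sigma/s}.
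$$
Write $s=m+\nu$ with $m$ an integer and $0\leq\nu<1$. If $\nu>0$, then
$$
\norm{\vert w\vert^\nu-\vert x\vert^\nu}_{p/\nu}\leq\norm{\vert w\vert-\vert x\vert}_p^\nu\lesssim1 .
$$
The first inequality is the generalized Powers-St\o rmer inequality (see
\cite[Section 2]{Ri}). The second holds because the modulus is Lipschitz on the selfadjoint
part of $L^p$, with constant $O(p)$, see \cite{CMPS}. Now insert
$w^m=x^m+\sum_{k=0}^{m-1}w^{m-1-k}hx^k$ in $a=\norm{\vert w\vert^\nu w^mh}_2$. Since
$(s+1)/p=\frac12$, H\"older's inequality gives
$$
a\leq b+Cb^{m/s}+\sum_{k=0}^{m-1}a^{(s-1-k)/s}\,b^{k/s}.
$$
If $a\geq b$, the last sum is at most $ma^{1-1/s}$. Hence $a\lesssim1+b$, as required.
\end{proof}

Let $(E_n)$ be a finite increasing sequence of trace preserving conditional expectations on
a semifinite von Neumann algebra. We use the two forms of Junge's Doob inequality \cite{J}.
If $1<r<\infty$ and $y\in L^r_+$, there is $b\in L^r_+$ with $\norm{b}_r\leq C_r\norm{y}_r$ and
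$E_ny\leq b$ for all $n$. If $1\leq r<\infty$ and $a_n\in L^r_+$, then
$\norm{\sum E_na_n}_r\leq C_r\norm{\sum a_n}_r$.

\begin{lemma}\label{Doob}
Let $0<\rho<p$, let $x\in L^p$ be selfadjoint and put $x_n=E_nx$. For positive
$a_n\in L^{p/(p-\rho)}$ we have
$$
\sum_n\tau(\vert x_n\vert^\rho a_n)\leq C_{p,\rho}\,\norm{x}_p^\rho\,\Bignorm{\sum_na_n}_{p/(p-\rho)} .
$$
\end{lemma}

\begin{proof}
There is $b\geq0$ with $\norm{b}_{p/2}\lesssim\norm{x}_p^2$ and $x_n^2\leq E_n(x^2)\leq b$. If
$\rho\leq2$, operator monotonicity gives $\vert x_n\vert^\rho\leq b^{\rho/2}$, and the result
follows. Let $\rho>2$. Replacing $a_n$ by $E_na_n$, we may assume that $a_n=E_na_n$. Then
$$
\tau(\vert x_n\vert^\rho a_n)=\tau(x_n\vert x_n\vert^{\rho-2}xa_n)
\leq\tau(\vert x_n\vert^\rho a_n)^{\frac12}\,\tau(\vert x_n\vert^{\rho-2}xa_nx)^{\frac12}.
$$
Thus $\tau(\vert x_n\vert^\rho a_n)\leq\tau(\vert x_n\vert^{\rho-2}xa_nx)$. By H\"older's
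inequality, the estimate for $\rho$ follows from the estimate for $\rho-2$ applied to the
$xa_nx$. We conclude by induction.
\end{proof}

Finally we recall \cite[Prop. 5.1]{KW}, which holds on any Banach space.

\begin{proposition}[Kalton-Weis]\label{KW}
If $A$ is $R$-sectorial of $R$-type $\omega$ and has a bounded $H^\infty$ functional calculus
on some sector, then it has one on $\Sigma_\theta$ for each $\theta\in(\omega,\pi)$.
\end{proposition}

\section{Contractivity implies $R$-sectoriality}

The idea is to apply the accretivity of $A$ to the partial sums of the random series to be
estimated, the terms being ordered by the size of the spectral parameter.

\begin{proof}[Proof of Theorem \ref{Main1}]
(1) For $p=2$ this is the usual resolvent bound. The spaces $L^p$ are $K$-convex, with
constants depending only on $p$, so $R$-boundedness passes to adjoints. We may thus assume
that $p>2$. Differentiating $\Phi(T_ty)\leq\Phi(y)$ at $t=0$, we obtain
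\begin{equation}\label{Accr}
\Phi'(y)(Ay)\geq0,\qquad y\in D(A).
\end{equation}
Take finitely many $z_k\in\Sigma_\omega$ and $x_k\in L^p$. Put $y_k=z_k(z_k+A)^{-1}x_k$, so
that $Ay_k=z_k(x_k-y_k)$. Let the $\zeta_k$ be independent and uniformly distributed on the
unit circle, on a probability space $\Omega$, and set
$$
F=\sum_k\zeta_kx_k,\qquad G=\sum_k\zeta_ky_k .
$$
By Kahane's inequalities and the contraction principle, it suffices to show that
$\norm{G}\lesssim\norm{F}/\cos\omega$, the norms being those of $L^p(\Omega;L^p)$.

For $n\in\Z$, let $K_n=\{k:\vert z_k\vert\leq2^n\}$ and $G_n=\sum_{k\in K_n}\zeta_ky_k$. For
$k\in K_n$, put
$$
a_{nk}=\E\,\Phi'(G_n)(\zeta_ky_k),\qquad b_{nk}=\E\,W(G_n,x_k).
$$
The pair $(G_n-2\zeta_ky_k,-\zeta_k)$ has the same distribution as $(G_n,\zeta_k)$. Hence for
any $h\in L^p$,
$$
\E\,\Phi'(G_n)(\zeta_kh)=\tfrac12\,\E\bigl(\Phi'(G_n)-\Phi'(G_n-2\zeta_ky_k)\bigr)(\zeta_kh).
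$$
Apply Lemma \ref{Deriv}, first with $h=y_k$ and then with $h=z_kx_k$. We find that
$a_{nk}\approx\E\,W(G_n,y_k)\geq0$ and
$$
\bigl\vert\E\,\Phi'(G_n)(\zeta_kz_kx_k)\bigr\vert\lesssim\vert z_k\vert\,(a_{nk}b_{nk})^{\frac12}.
$$
Next, $\E\,\Phi(G_n)$ does not change if $\zeta_k$ is replaced by $e^{it}\zeta_k$.
Differentiation in $t$ gives $\E\,\Phi'(G_n)(i\zeta_ky_k)=0$, whence
$$
\E\,\Phi'(G_n)(\zeta_kz_ky_k)={\rm Re}(z_k)\,a_{nk}\geq\cos\omega\,\vert z_k\vert\,a_{nk}.
$$
Therefore (\ref{Accr}), applied to $y=G_n$ and averaged, implies that
$$
\cos\omega\sum_{k\in K_n}\vert z_k\vert a_{nk}\lesssim
\sum_{k\in K_n}\vert z_k\vert(a_{nk}b_{nk})^{\frac12}.
$$
By Cauchy-Schwarz,
\begin{equation}\label{ab}
\sum_{k\in K_n}\vert z_k\vert a_{nk}\lesssim\frac1{\cos^2\omega}\sum_{k\in K_n}\vert z_k\vert b_{nk}.
\end{equation}

Since $\Phi$ is convex and the $a_{nk}$ are nonnegative,
$$
\E\,\Phi(G_n)-\E\,\Phi(G_{n-1})\leq\sum_{k\in K_n\setminus K_{n-1}}a_{nk}
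\leq2\sum_{k\in K_n}2^{-n}\vert z_k\vert a_{nk}.
$$
Sum over a finite interval of integers $n$, along which $G_n$ goes from $0$ to $G$, and use
(\ref{ab}). With $c_n=\sum_{k\in K_n}2^{-n}\vert z_k\vert\hat x_k^2$, we obtain
$$
\norm{G}^p\lesssim\frac1{\cos^2\omega}\sum_n\E\,\tau\bigl(\vert\hat G_n\vert^{p-2}c_n\bigr).
$$
Now $(\hat G_n)$ is a selfadjoint martingale over $L^\infty(\Omega)\overline\otimes M_2(M)$
with final value $\hat G$. Moreover $\sum_nc_n\leq2\sum_k\hat x_k^2=2\,\E\hat F^2$, so
$\norm{\sum_nc_n}_{p/2}\leq2\norm{F}^2$. Lemma \ref{Doob} with $\rho=p-2$ yields
$$
\norm{G}^p\lesssim\frac1{\cos^2\omega}\,\norm{G}^{p-2}\norm{F}^2,
$$
which is the desired estimate.

(2) For $\vert\nu\vert<\delta$, the operator $-e^{i\nu}A$ generates a contraction semigroup.
By (1), the operators $z(z+A)^{-1}$ are $R$-bounded on $e^{-i\nu}\Sigma_\omega$ for each
$\omega<\frac\pi2$. If $\theta>\frac\pi2-\delta$, three such sectors cover $\Sigma_{\pi-\theta}$.
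Thus $A$ has $R$-type $\frac\pi2-\delta$. Since $L^p$ is a UMD space, maximal regularity
follows from Weis' characterization \cite{W1}. For an operator of $R$-type $<\frac\pi2$, the
equivalence of the square functions is proved in \cite{LM1} and \cite[Chap.~6]{JLX}.
\end{proof}

\section{Contractivity on two spaces implies a bounded calculus}

As in the heat flow method of \cite{CD}, we look for a convex function of two variables
$(v,u)$ which decreases along the semigroup. Its convexity should control $W(v,h)$, where
$h$ is an increment of $u$. An average of the functions $\Phi(v+cu)$ over scalars $c$ is the
obvious candidate, but a large $u$ can hide $v$. Indeed for matrix units
$v=e_{11}$, $u=\Lambda e_{12}$, $h=e_{21}$, we have
$$
W(v+cu,h)=(1+\vert c\Lambda\vert^2)^{\frac{p-4}2}\,W(v,h),
$$
which tends to $0$ as $\Lambda\to\infty$ if $p<4$ and $c\neq0$. So we have to truncate $u$,
by a procedure which is compatible with all contractions. We use a variational problem whose
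Euler equation has the form $\gamma''=J(\gamma)$. As discovered by Keller and Osserman
\cite{Ke,Os} in the scalar case, solutions of such equations obey interior bounds which do
not depend on the boundary data.

We keep $2<p<\infty$ and the convention of Section 2 on constants, which may now also depend
on the angle $\theta$ introduced below. Let $Y=L^2\cap L^p$. We call
$\Psi\colon Y^2\to[0,\infty)$ \emph{admissible} if it is convex and
$\Psi(Sv,Su)\leq\Psi(v,u)$ for every linear map $S\colon Y\to Y$ which is contractive for
both $\norm{\ }_2$ and $\norm{\ }_p$. For ${\bf x},{\bf h}\in Y^2$, put
$$
\Delta\Psi({\bf x};{\bf h})=\Psi({\bf x}+{\bf h})+\Psi({\bf x}-{\bf h})-2\Psi({\bf x})\geq0 .
$$

\begin{proposition}\label{Bellman}
There is an admissible function $\Psi$, with $\Psi(v,u)\lesssim\Phi(v)+\Phi(u)$, which has the
following property. For each $(v,u)\in Y^2$ there is a seminorm $n$ on $Y$ such that for all
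$h,k\in Y$,
\begin{gather}
\norm{\chi_{[1,2]}(\vert\hat v\vert)\hat h}_2\lesssim n(h)\leq\norm{h}_2,\label{n1}\\
n(h)^2\lesssim\Delta\Psi\bigl((v,u);(k,h)\bigr)+n(k)^2 .\label{n2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the reflexive space of all paths
$\gamma\in H^1(0,1;L^2)\cap L^p(0,1;L^p)$ with $\gamma(0)\in L^p$. Define
\begin{gather*}
I(v,\gamma)=\int_0^1\bigl(\norm{\gamma'(t)}_2^2+\Phi(\gamma(t))\bigr)\,dt
+\int_1^2\Phi\bigl(v+c\gamma(0)\bigr)\,dc,\\
\Psi(v,u)=\min\{I(v,\gamma):\gamma\in\mathcal P,\ \gamma(1)=u\}.
\end{gather*}
The minimum exists because $I(v,\cdot)$ is convex, continuous and coercive on this affine
subspace. The function $I$ is jointly convex and $I(Sv,S\gamma)\leq I(v,\gamma)$, so $\Psi$ is
admissible. The constant path gives the upper bound.

Fix $(v,u)$ and a minimizer $\gamma$, and put $w_c=v+c\gamma(0)$. For each $\xi\in\mathcal P$
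with $\xi(1)=0$, we have the Euler equation
\begin{equation}\label{Euler}
\int_0^1\bigl(2\tau(\hat\gamma'\hat\xi')+p\,\tau(J(\hat\gamma)\hat\xi)\bigr)\,dt
+p\int_1^2c\,\tau\bigl(J(\hat w_c)\hat\xi(0)\bigr)\,dc=0 .
\end{equation}
We define
$$
n_c(h)=\norm{\min(1,\vert\hat w_c\vert)^s\,\hat h}_2,\qquad n(h)^2=\int_1^2n_c(h)^2\,dc .
$$
Note that $n_c(h)\leq\norm{h}_2$ and $n_c(h)^2\leq W(w_c,h)$.

\smallskip
\emph{Proof of (\ref{n2}).} Let $\gamma+\xi_\pm$ be minimizers for $(v\pm k,u\pm h)$, and expand
both values of $I$ around $(v,\gamma)$. The first order terms add up to $0$, by (\ref{Euler})
applied to $\xi_++\xi_-$. All the remainders are nonnegative. Put $y=\xi_+(0)$. Since
$\xi_+(1)=h$, Lemma \ref{Taylor} gives
\begin{align*}
\Delta\Psi\bigl((v,u);(k,h)\bigr)&\geq\int_0^1\norm{\xi_+'}_2^2\,dt+\int_1^2B(w_c,k+cy)\,dc\\
&\gtrsim\norm{h-y}_2^2+\int_1^2n_c(k+cy)^2\,dc .
\end{align*}
For $1\leq c\leq2$ we have $n_c(h)\leq n_c(ch)\leq n_c(k+cy)+n_c(k)+2\norm{h-y}_2$, and
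(\ref{n2}) follows.

\smallskip
\emph{An interior bound.} Put $e=\chi_{[1,2]}(\vert\hat v\vert)$ and
$Z=\int_1^2\vert\hat w_c\vert^p\,dc$. Both are diagonal $2\times2$ matrices, $\tau(e)<\infty$
and $Z\in L^1$. We claim that
\begin{equation}\label{KO}
eZe\leq Ce,
\end{equation}
where $C$ does not depend on $u$ or $v$.

Let $a={\rm diag}(a_1,a_2)$ be a positive diagonal element of $eM_2(M)e$. Let
$\kappa=2p/(p-2)$ and $\phi(t)=(1-t)^\kappa$, so that $\phi'^2/\phi=\kappa^2\phi^{2/p}$. We use
(\ref{Euler}) with $\xi=\phi\,(a_1\gamma+\gamma a_2)$, that is,
$\hat\xi=\phi\,(a\hat\gamma+\hat\gamma a)$. We have
$$
2\tau(\hat\gamma'\hat\xi')=4\phi\,\tau(a\hat\gamma'^2)+4\phi'\,{\rm Re}\,\tau(a\hat\gamma\hat\gamma')
\geq-\kappa^2\phi^{2/p}\,\tau(a\hat\gamma^2)
$$
and $p\,\tau(J(\hat\gamma)\hat\xi)=2p\,\phi\,\tau(a\vert\hat\gamma\vert^p)$. The function
$2p\lambda^p-\kappa^2\lambda^2$ is bounded below on $[0,\infty)$. Applying it to
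$\phi^{1/p}\vert\hat\gamma\vert$, we see that the first integrand in (\ref{Euler}) is at least
$-C\tau(a)$. As $c\gamma(0)=w_c-v$, it follows that
$$
\tau(Za)\leq C\tau(a)+\int_1^2\bigl\vert\tau(J(\hat w_c)\hat va)\bigr\vert\,dc .
$$
Put $\tilde a=\frac15(a+\hat va\hat v)$. This is again a positive diagonal element of
$eM_2(M)e$, with $\tau(\tilde a)\leq\tau(a)$ and $\norm{\tilde a}_\infty\leq\norm{a}_\infty$. By
Cauchy-Schwarz and the inequality $\lambda^{p-1}\leq\frac15\lambda^p+5^{p-1}$,
$$
\bigl\vert\tau(J(\hat w_c)\hat va)\bigr\vert\leq\tfrac52\,\tau(\vert\hat w_c\vert^{p-1}\tilde a)
\leq\tfrac12\,\tau(\vert\hat w_c\vert^p\tilde a)+5^p\tau(a).
$$
Thus $\tau(Za)\leq C\tau(a)+\frac12\tau(Z\tilde a)$, with a new constant $C$. After $m$
iterations we get $\tau(Za)\leq2C\tau(a)+2^{-m}\norm{Z}_1\norm{a}_\infty$. Letting
$m\to\infty$ proves (\ref{KO}), because $eZe$ is diagonal.

\smallskip
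\emph{Proof of (\ref{n1}).} Let $N$ be the integer with $s\leq N<s+1$. Then $2N<p$, so
(\ref{KO}) gives $\int_1^2e\hat w_c^{2N}e\,dc\leq(1+C)e$. Write
$\hat w_c^Ne=\sum_{i=0}^Nc^ib_i$, where $b_0=\hat v^Ne$. The Gram matrix of $1,c,\ldots,c^N$ in
$L^2(1,2)$ is positive definite, hence
$\sum b_i^*b_i\lesssim\int_1^2e\hat w_c^{2N}e\,dc$. So the $b_i$ are bounded, and
$\norm{\hat w_c^Ne}_\infty\lesssim1$ for $1\leq c\leq2$.

Since $N\geq s$, we can write $\lambda^N=g(\lambda)\min(1,\vert\lambda\vert)^s$ with $g$ real and
$g(\lambda)^2\leq1+\lambda^{2N}$. Then $\norm{e\,g(\hat w_c)}_\infty\lesssim1$, and therefore
$\norm{e\hat w_c^N\hat h}_2\lesssim n_c(h)$. Using the Gram matrix once more, we conclude that
$$
\norm{e\hat h}_2^2\leq\norm{e\hat v^N\hat h}_2^2\leq\sum_i\norm{b_i^*\hat h}_2^2
\lesssim\int_1^2\norm{e\hat w_c^N\hat h}_2^2\,dc\lesssim n(h)^2 .\qedhere
$$
\end{proof}

Assume now that $(T_t)_{t\geq0}$ is a contraction semigroup on $L^2$ and on $L^p$, and fix
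$\theta\in(\frac\pi2,\pi)$. Let $\CC$ be the set of all analytic functions $\psi$ on
$\Sigma_\theta$ which are real on $(0,\infty)$ and satisfy
$\vert\psi(z)\vert\leq\min(\vert z\vert^{1/2},\vert z\vert^{-1})$. Put
$$
\varphi(z)=(1+\sqrt z)^{-1},\qquad A_j=4^{-j}A,\qquad P_j=\varphi(A_j),\qquad j\in\Z .
$$
The function $\varphi$ is the Laplace transform of the probability density
$$
\rho(t)=\frac1\pi\int_0^\infty e^{-t\lambda}\frac{\sqrt\lambda}{1+\lambda}\,d\lambda
\approx\min(t^{-\frac12},t^{-\frac32}).
$$
So $P_j$ is an average of the $T_t$, hence a contraction on $L^2$ and on $L^p$. Here and below
we use the compatibility of the holomorphic and Hille-Phillips calculi
\cite[Section 3.3]{H}. A computation with the symbols shows that
\begin{equation}\label{Res}
P_j=\tfrac12(1+P_j)P_{j+1},\qquad P_{j+k}-P_j=(2^k-1)(1-P_{j+k})P_j .
\end{equation}

\begin{lemma}\label{Tele}
There is $\eta>0$, depending only on $\theta$, such that
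$$
\sum_{j\in\Z}\Delta\Psi\bigl(P_j{\bf x};\eta\,\psi_j(A_j){\bf x}\bigr)\leq2\Psi({\bf x})
$$
for every admissible $\Psi$, every ${\bf x}\in Y^2$ and all $\psi_j\in\CC$. In particular,
\begin{equation}\label{lp}
\sum_j\norm{\psi_j(A_j)u}_2^2\lesssim\norm{u}_2^2,\qquad
\sum_j\norm{\psi_j(A_j)u}_p^p\lesssim\norm{u}_p^p,\qquad u\in Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\in\CC$ and $g(z)=(1+\frac12\sqrt z)\psi(z)$. Then
$\vert g(z)\vert\leq2\min(\vert z\vert^{1/2},\vert z\vert^{-1/2})$. For
$\frac\pi2<\nu<\theta$, Cauchy's formula shows that $g$ is the Laplace transform of
$$
b(t)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}e^{tz}g(z)\,dz,
$$
the contour being oriented upwards. The function $b$ is real, $\vert b\vert\lesssim\rho$, and
$\int_0^\infty b=g(0+)=0$. For $\eta$ small enough, $\frac12+\frac12\varphi\pm\eta g$ are thus
Laplace transforms of probability measures. By (\ref{Res}),
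$$
P_j\pm\eta\,\psi(A_j)=\bigl(\tfrac12+\tfrac12\varphi\pm\eta g\bigr)(A_j)\,P_{j+1},
$$
and the first factor on the right is contractive on $L^2$ and on $L^p$. So the $j$-th term of
the sum is at most $2\Psi(P_{j+1}{\bf x})-2\Psi(P_j{\bf x})$. These differences telescope, and
$0\leq\Psi(P_j{\bf x})\leq\Psi({\bf x})$. To get (\ref{lp}), take $\Psi(v,u)=\norm{u}_2^2$, and
then $\Psi(v,u)=\Phi(u)$ together with Lemma \ref{Taylor}.
\end{proof}

In the next two lemmas, $f\in H_0^\infty(\Sigma_\theta)$ is real on $(0,\infty)$,
$\vert f\vert\leq1$, $u\in Y$, and
$$
v=f(A)u,\qquad v_j=P_jv .
$$
If $\psi\in\CC$, then $\psi\,f(4^j\cdot)\in\CC$ as well. Consequently
\begin{equation}\label{Module}
\{\psi(A_j)v:\psi\in\CC\}\subset\{\psi(A_j)u:\psi\in\CC\},\qquad j\in\Z .
\end{equation}

\begin{lemma}\label{Weak}
Assume that $\norm{u}_p\leq1$ and let $m=\max(1,\norm{v}_p)$. Let $h_j=\psi_j(A_j)u$, with
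$\psi_j\in\CC$. Then
$$
\sum_j\norm{\chi_{[\lambda,2\lambda]}(\vert\hat v_j\vert)\hat h_j}_2^2
\lesssim\Bigl(\frac m\lambda\Bigr)^{p-2},\qquad\lambda>0 .
$$
\end{lemma}

\begin{proof}
Let $L\geq1$ and ${\bf x}=\lambda^{-1}(v,Lu)$. Let $n_j$ be the seminorm which Proposition
\ref{Bellman} attaches to $P_j{\bf x}$, and put
$$
U=\sum_j\,\sup_{\psi\in\CC}n_j\bigl(\psi(A_j)u\bigr)^2 .
$$
This is finite, by (\ref{n1}) and (\ref{lp}). Apply (\ref{n2}) and Lemma \ref{Tele} to an
arbitrary sequence in $\CC$, and take the supremum over all such sequences. By
(\ref{Module}), the terms $n(k)^2$ contribute at most $\eta^2\lambda^{-2}U$. Hence
$$
L^2\lambda^{-2}U\leq C\lambda^{-p}(m^p+L^p)+C\lambda^{-2}U,
$$
where we may assume that $C\geq1$. The choice $L=\sqrt{2C}\,m$ gives
$U\lesssim(m/\lambda)^{p-2}$. It remains to use the first inequality in (\ref{n1}).
\end{proof}

\begin{lemma}\label{Reverse}
There are $\psi_j\in\CC$ such that the elements $h_j=\psi_j(A_j)u$ satisfy
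$$
\Phi(v)\lesssim\sum_j\bigl(W(v_j,h_j)+\Phi(h_j)\bigr).
$$
\end{lemma}

\begin{proof}
By dominated convergence in the Cauchy integral, $v_j\to0$ as $j\to-\infty$ and $v_j\to v$ as
$j\to\infty$. For $k\geq1$, put $y_{j,k}=(1-P_{j+k})v_j$. By (\ref{Res}),
$v_{j+k}=v_j+(2^k-1)y_{j,k}$. Convexity gives
$$
\Phi'(v_j)y_{j,k}\geq\Phi(v_j)-\Phi(P_{j+k}v_j)\geq0
$$
and $\Phi(v_j+y_{j,k})-\Phi(v_j)\leq(2^k-1)^{-1}(\Phi(v_{j+k})-\Phi(v_j))$. Summing over $j$, we
obtain
\begin{equation}\label{Tail}
\sum_j\Phi'(v_j)y_{j,k}+\sum_jB(v_j,y_{j,k})\leq\frac k{2^k-1}\,\Phi(v),
\end{equation}
where all the terms are nonnegative.

Fix $j$, and put $S=\frac12(1+P_{j+2})$ and $d=v_{j+3}-v_j=7y_{j,3}$. The function
$Q=\Phi-\Phi\circ S$ is nonnegative, $\Phi\circ S$ is convex, and $Sv_{j+3}=v_{j+2}$. Hence
\begin{align*}
\Phi(v_{j+3})-\Phi(v_{j+2})&\leq Q(v_j+d)+Q(v_j-d)\\
&\leq2Q(v_j)+B(v_j,d)+B(v_j,-d).
\end{align*}
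Further $2Q(v_j)\leq2\Phi'(v_j)(v_j-Sv_j)=\Phi'(v_j)y_{j,2}$. By (\ref{Tail}), the sum of these
terms over $j$ is at most $\frac23\Phi(v)$. We deduce from Lemma \ref{Taylor} that for any
$k$,
$$
\Phi(v)\lesssim\sum_jB(v_j,y_{j,3})\lesssim\sum_jB(v_j,y_{j,3}-y_{j,k})+\sum_jB(v_j,y_{j,k}),
$$
with constants independent of $k$. By (\ref{Tail}) again, we can fix $k$ so large that the last
sum is absorbed by the left-hand side. The same $k$ works for all $p$ in a compact subset of
$(2,\infty)$. Finally,
$$
y_{j,3}-y_{j,k}=(P_{j+k}-P_{j+3})P_jv=C\psi(A_j)v
$$
for some $\psi\in\CC$ and some $C$ depending only on $k$. We conclude by (\ref{Module}) and
Lemma \ref{Taylor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
By interpolation, $(T_t)_{t\geq0}$ is a strongly continuous contraction semigroup on $L^r$ for
all $r$ strictly between $2$ and $q$. Moving $q$ slightly towards $2$, and passing to the adjoint
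semigroup if $q<2$, we may assume that $2<q<\infty$ and that this holds for all $r\in[2,q]$.
Every $f\in H_0^\infty(\Sigma_\theta)$ can be written as $f_1+if_2$, with $f_1,f_2$ real on
$(0,\infty)$ and bounded by $\sup\vert f\vert$. So we consider $f$ as in the last two lemmas.

Let $\norm{u}_2\leq1$ and $\norm{u}_q\leq1$, let $v=f(A)u$, and put $m(r)=\max(1,\norm{v}_r)$.
The function $m$ is bounded on $[2,q]$, though a priori not uniformly in $f$. Let
$2<r<p\leq q$. Take the elements $h_j$ given by Lemma \ref{Reverse} for the exponent $r$. By
(\ref{lp}), $\sum\norm{h_j}_2^2\lesssim1$ and $\sum\norm{h_j}_r^r\lesssim1$. Split the spectrum of
$\vert\hat v_j\vert$ at the points $2^im(p)$, $i\geq0$, and apply Lemma \ref{Weak} for the exponent
$p$. This gives
\begin{align*}
m(r)^r&\lesssim1+\sum_j\tau\bigl(\vert\hat v_j\vert^{r-2}\hat h_j^2\bigr)\\
&\lesssim m(p)^{r-2}+\sum_{i\geq0}\bigl(2^im(p)\bigr)^{r-2}\,2^{-i(p-2)}
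\lesssim\frac{m(p)^{r-2}}{p-r},
\end{align*}
uniformly for $r$ bounded away from $2$. Fix $p_0\in(2,q)$ and let $p_i=q-2^{-i}(q-p_0)$. Then
$$
\log m(p_i)\leq C(1+i)+\Bigl(1-\frac2q\Bigr)\log m(p_{i+1}),\qquad i\geq0,
$$
where $C$ depends only on $p_0,q,\theta$. Since $m$ is bounded, iteration yields
$$
\log m(p_0)\leq C\sum_{i\geq0}(1+i)\Bigl(1-\frac2q\Bigr)^i<\infty .
$$

This bound does not depend on $f$, $u$ or $(M,\tau)$. Any nonzero $u\in L^2\cap L^q$ can be
normalized in both spaces by multiplying $u$ and $\tau$ by positive constants. Hence for
$0<\vartheta<1$ and $\frac1p=\frac{1-\vartheta}2+\frac\vartheta q$,
$$
\norm{f(A)u}_p\leq C_{p,q,\theta}\,\norm{u}_2^{1-\vartheta}\norm{u}_q^\vartheta,
\qquad u\in L^2\cap L^q .
$$
Thus $f(A)$ maps the real interpolation space $(L^2,L^q)_{\vartheta,1}$ into $L^p$, uniformly in
$f$. Use this for two values of $\vartheta$, one on each side of a given one. The reiteration
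theorem \cite[Section 3.5]{BL} and the identity $(L^2,L^q)_{\vartheta,p}=L^p$ (see \cite{PX}) show
that $f(A)$ is uniformly bounded on $L^p$. This proves (1).

Part (2) follows from (1), Theorem \ref{Main1} and Proposition \ref{KW}. That a bounded calculus
of angle $<\frac\pi2$ implies the two-sided square function estimates is shown in
\cite[Chap.~7]{JLX}.
\end{proof}

\section{Analyticity does not imply equivalence of square functions}

Like Kalton and Lancien \cite{KL}, we exploit two inequivalent unconditional sequences spanning
complemented subspaces. Here we link them by long Jordan blocks. See \cite{KLW} for a general
study of square function spaces, with counterexamples on subspaces of $L^p$.

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $a=\max(p,2)$, $b=\min(p,2)$ and $X=\ell^a\oplus_1\ell^b$. Then $L^p(0,1)$ is isomorphic to
$L^p(0,1)\oplus X$. We construct $A$ on $X$ and let it be the identity on the other summand.

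Split the positive integers into consecutive finite intervals $I_1,I_2,\ldots$, whose lengths will
be chosen later. For $n\in I_k$, take unit basis vectors $e_{n,0},\ldots,e_{n,k-1}$ of $\ell^a$ and
$e_{n,k}$ of $\ell^b$, in such a way that each basis vector is used exactly once. On their span
$X_n$, define $N_ne_{n,i}=k^{-1}e_{n,i+1}$ for $i<k$ and $N_ne_{n,k}=0$. Let $A$ be the direct sum
of the operators $2^n\exp(N_n)$, with its maximal domain.

Fix $\omega>0$ and let $z\notin\overline{\Sigma_\omega}$. On $X_n$ we have
$$
z(z-A)^{-1}=\frac z{z-2^n}+\sum_{i\geq1}\frac{z\,2^{ni}}{(z-2^n)^{i+1}}\,(\exp(N_n)-1)^i .
$$
The first terms define a diagonal operator on $X$, bounded uniformly in $z$. Each $N_n$ is
nilpotent and $\norm{N_n}\to0$. So the sum over $i$ has norm at most
$C_\omega\min(2^{-n}\vert z\vert,2^n\vert z\vert^{-1})$, which is summable in $n$, uniformly in $z$.
Thus $A$ is sectorial of type $\omega$.

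Consider a finite sum $\sum g_i(t)x_i$, with $g_i\in L^2(dt/t)$ and $x_i\in L^p(0,1)$. Its square
function norm is a fixed multiple of $(\E\norm{\sum\xi_ix_i}_p^p)^{1/p}$, where $(\xi_i)$ is a complex
Gaussian vector with the same Gram matrix as $(g_i)$. If the $x_i$ correspond to distinct basis
vectors of $X$, Kahane's inequalities show that this is equivalent to
$\norm{\sum\norm{g_i}_2\,x_i}_X$.

Let $\psi_\alpha(t)=t^\alpha e^{-t}$ and $D=t\frac d{dt}$. For $n\in I_k$, Taylor's formula gives
$$
\psi_\alpha(tA)e_{n,0}=\sum_{i=0}^k\frac1{k^i\,i!}\,(D^i\psi_\alpha)(2^nt)\,e_{n,i}.
$$
Put $x_k=\sum_{n\in I_k}e_{n,0}$ and $c_{k,i}(\alpha)=\norm{D^i\psi_\alpha}_{L^2(dt/t)}/(k^i\,i!)$.
Then
$$
\norm{x_k}_{A,\alpha}\approx\vert I_k\vert^{\frac1a}\Bigl(\sum_{i<k}c_{k,i}(\alpha)^a\Bigr)^{\frac1a}
+\vert I_k\vert^{\frac1b}\,c_{k,k}(\alpha),
$$
with constants depending only on $p$. The $c_{k,i}$ are positive and continuous, and $b<a$. We
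choose $\vert I_k\vert$ so large that the second term exceeds the first for all
$\alpha\in[\frac1k,k]$. Let $0<\alpha<\beta$. For large $k$, Plancherel's theorem for the Mellin
transform yields
$$
\frac{\norm{x_k}_{A,\beta}^2}{\norm{x_k}_{A,\alpha}^2}\approx
\frac{\int_{\mathbb R}y^{2k}\vert\Gamma(\beta+iy)\vert^2\,dy}
{\int_{\mathbb R}y^{2k}\vert\Gamma(\alpha+iy)\vert^2\,dy}.
$$
By Stirling's formula, $\vert\Gamma(\beta+iy)/\Gamma(\alpha+iy)\vert\to\infty$ as
$\vert y\vert\to\infty$. The share of any bounded interval in the denominator tends to $0$ as
$k\to\infty$. Hence the quotient tends to $\infty$.
\end{proof}

\section{Concluding remarks}

\noindent
{\it 6.1 Examples.} In Theorem \ref{Main2}, assume that the $T_t$ are selfadjoint on $L^2(M)$, and
write $\frac1p=\frac{1-\vartheta}2+\frac\vartheta q$. By Stein's interpolation theorem, the semigroup
is contractive on $L^p(M)$ in the sector of angle $(1-\vartheta)\frac\pi2$. So the calculus is bounded
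for all $\theta>\vartheta\frac\pi2$. Taking $q=1$ or $\infty$, we see that every diffusion semigroup in
the sense of \cite[Chap.~5]{JLX} has a bounded $H^\infty(\Sigma_\theta)$ calculus on $L^p(M)$ for
$1<p<\infty$ and $\theta>\pi\vert\frac1p-\frac12\vert$.

A Schur multiplier which is contractive on the Schatten class $S^q$ has entries of modulus at most
$1$, hence is contractive on $S^2$. So Theorem \ref{Main2} applies to every contraction semigroup of
Schur multipliers on $S^q$.

\smallskip\noindent
{\it 6.2 Subspaces and quotients.} The proof in Section 3 only applies $A$ to linear combinations
of the $y_k$. Hence the assertions of Theorem \ref{Main1} on $R$-sectoriality and maximal regularity
hold on every closed subspace of $L^p(M)$ if $p\geq2$. By duality, they hold on every quotient of
$L^p(M)$ if $p\leq2$.

\smallskip\noindent
{\it 6.3 A single exponent.} We have not been able to decide whether contractivity on one space
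$L^p(M)$ already gives a bounded $H^\infty$ calculus on that space. Our argument uses $L^2(M)$ in the
term $\norm{\gamma'}_2^2$ of Proposition \ref{Bellman}. It also loses the endpoint $p=q$, because
Lemma \ref{Weak} is only an estimate of weak type.

\begin{thebibliography}{99}

\bibitem{Ar} C. Arhancet, {\it A modular theory of contractive projections on Banach spaces with
applications to noncommutative $L^p$-spaces}, arXiv:2610.03375.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, {\it Interpolation spaces}, Springer, 1976.

\bibitem{CD} A. Carbonaro and O. Dragi\v cevi\'c, {\it Functional calculus for generators of symmetric
contraction semigroups}, Duke Math. J. 166 (2017).

\bibitem{CMPS} M. Caspers, S. Montgomery-Smith, D. Potapov and F. Sukochev, {\it The best constants for
operator Lipschitz functions on Schatten classes}, J. Funct. Anal. 267 (2014).

\bibitem{CDMY} M. Cowling, I. Doust, A. McIntosh and A. Yagi, {\it Banach space operators with a bounded
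$H^\infty$ functional calculus}, J. Austral. Math. Soc. Ser. A 60 (1996).

\bibitem{Fa} S. Fackler, {\it Regularity properties of sectorial operators: counterexamples and open
problems}, arXiv:1407.1142.

\bibitem{Fe} G. Fendler, {\it Dilations of one parameter semigroups of positive contractions on $L^p$
spaces}, Canad. J. Math. 49 (1997).

\bibitem{H} M. Haase, {\it The functional calculus for sectorial operators}, Birkh\"auser, 2006.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, {\it Analysis in Banach spaces II},
Springer, 2017.

\bibitem{J} M. Junge, {\it Doob's inequality for non-commutative martingales}, J. Reine Angew. Math. 549
(2002).

\bibitem{JL} M. Junge and C. Le Merdy, {\it Dilations and rigid factorisations on noncommutative
$L^p$-spaces}, J. Funct. Anal. 249 (2007).

\bibitem{JLX} M. Junge, C. Le Merdy and Q. Xu, {\it $H^\infty$ functional calculus and square functions on
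noncommutative $L^p$-spaces}, Ast\'erisque 305 (2006).

\bibitem{KL} N. Kalton and G. Lancien, {\it A solution to the problem of $L^p$-maximal regularity},
Math. Z. 235 (2000).

\bibitem{KLW} N. Kalton, E. Lorist and L. Weis, {\it Euclidean structures and operator theory in Banach
spaces}, arXiv:1912.09347.

\bibitem{KW} N. Kalton and L. Weis, {\it The $H^\infty$-calculus and sums of closed operators}, Math. Ann.
321 (2001).

\bibitem{Ke} J. B. Keller, {\it On solutions of $\Delta u=f(u)$}, Comm. Pure Appl. Math. 10 (1957).

\bibitem{La} D. Lamberton, {\it \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de
contractions dans les espaces $L^p$}, J. Funct. Anal. 72 (1987).

\bibitem{LM1} C. Le Merdy, {\it On square functions associated to sectorial operators}, Bull. Soc. Math.
France 132 (2004).

\bibitem{LM2} C. Le Merdy, {\it A sharp equivalence between $H^\infty$ functional calculus and square
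function estimates}, arXiv:1111.3719.

\bibitem{LMX} C. Le Merdy and Q. Xu, {\it Maximal theorems and square functions for analytic operators on
$L^p$-spaces}, J. London Math. Soc. 86 (2012).

\bibitem{SMR} {\it New thoughts on stochastic maximal regularity: a harmonic analytic approach}, preprint,
arXiv:2612.29345.

\bibitem{Os} R. Osserman, {\it On the inequality $\Delta u\geq f(u)$}, Pacific J. Math. 7 (1957).

\bibitem{PX} G. Pisier and Q. Xu, {\it Non-commutative $L^p$-spaces}, in Handbook of the geometry of Banach
spaces, Vol. 2, North-Holland, 2003.

\bibitem{Ri} \'E. Ricard, {\it H\"older estimates for the noncommutative Mazur maps}, Arch. Math. 104 (2015).

\bibitem{W1} L. Weis, {\it Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity}, Math.
Ann. 319 (2001).

\bibitem{W2} L. Weis, {\it A new approach to maximal $L_p$-regularity}, in Evolution equations and their
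applications in physical and life sciences, Dekker, 2001.

\end{thebibliography}

\end{document}
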